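\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\IR}{\mathbb{R}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Eu}{Eu}
\DeclareMathOperator{\MinVol}{MinVol}

\numberwithin{equation}{section}
\newtheorem{Theorem}[equation]{Theorem}
\newtheorem{Lemma}[equation]{Lemma}
\newtheorem{Corollary}[equation]{Corollary}
\newtheorem{Proposition}[equation]{Proposition}
\newtheorem{Claim}[equation]{Claim}

\title[Exponential Betti number bounds]{Exponential Betti number bounds for manifolds with pinched or bounded curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the total real Betti number of a closed, positively $\delta$-pinched manifold grows at most exponentially with the dimension, for every $\delta>0$. The same holds for manifolds of bounded curvature and diameter: if $|{\sec}|\le 1$ and $\diam\le D$ in dimension $n$, then the total Betti number is at most $2^ne^{5nD}$. For these classes this establishes the growth predicted by Gromov's Betti number conjecture, and the base of the exponential tends to the optimal value $2$ as $D\to0$.

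We also determine, up to a factor $C^n$, the best constant in the inequality between Euler characteristic and minimal volume. Lastly, we show that under a lower Ricci curvature bound it suffices to control the sectional curvature in $L^{n/2}$.

The proofs rest on a bound of optimal order for the Weitzenb\"ock operator in terms of the sectional curvature.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
\subsection{Introduction}
This paper concerns the total Betti number
\[ b(M):=\sum_{p=0}^n b_p(M;\IR) \]
of a closed Riemannian $n$-manifold, and the rate at which it can grow with $n$ under curvature restrictions. Gromov \cite{Gro81} bounded $b(M)$ in terms of $n$, the diameter and a lower bound on the sectional curvature. For non-negative curvature he conjectured that the torus is extremal, that is, $b(M)\le 2^n$. His bound is doubly exponential in $n$, and Abresch \cite{Abr} reduced it to $\exp(O(n^3))$. No bound of the form $C^n$ is known. To our knowledge, this weak form of the conjecture has been open even for $\delta$-pinched manifolds, apart from pinching constants close to or above $\frac14$ (see \cite{AM}). Its analog for manifolds with $|{\sec}|\le1$ and $\diam\le D$ has been open for every fixed $D>0$.

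We settle both of these cases. More precisely, we will prove that
\begin{alignat}{2}
 0<\delta\le\sec\le1 \qquad&\Longrightarrow\qquad && b(M)\le 55^n\,\delta^{-n/2}, \label{eq_intro_pinched}\\
 |{\sec}|\le1,\quad \diam\le D \qquad&\Longrightarrow\qquad && b(M)\le 2^n e^{5nD}. \label{eq_intro_diam}
\end{alignat}
No assumption is made on the volume or the fundamental group. Flat tori show that the factor $2^n$ in (\ref{eq_intro_diam}) cannot be lowered. We will also prove that
\begin{equation}\label{eq_intro_chi}
 |{\sec}|\le1\qquad\Longrightarrow\qquad |\chi(M)|\le 9^n\cdot\frac{2|M|}{|S^n|},
\end{equation}
where $|S^n|$ is the volume of the unit sphere. In even dimensions, round spheres and hyperbolic manifolds give equality once the factor $9^n$ is removed.

Let us compare these bounds with earlier work. Covering arguments, which go back to Weinstein \cite{Wei}, use $C^n$ balls and count the simplices of dimension at most $n$ in the nerve. This leads to bounds of size $C^{n^2}$. The analytic approach of Li \cite{Li}, Gallot \cite{Gal} and B\'erard and Besson \cite{BB}, surveyed in \cite{Ber}, is the one that we follow. Combined with the known curvature estimates it gives bounds of size $n^{cn}$, as we explain below. The estimates for the Euler characteristic in \cite{Berger, BK} also lose a factor of this size. A different method, based on the entropy of the geodesic flow, bounds the Betti numbers of simply connected, formal manifolds with positive Ricci curvature; see Paternain and Petean \cite{PP}.

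\subsection{The size of the Weitzenb\"ock operator}\label{subsec_size}
Write the Hodge Laplacian as $\nabla^*\nabla+\RR$. Suppose that $|{\sec}|\le 1$ and $\diam\le1$, and that $\|\RR\|\le\Lambda$ for some $\Lambda\ge n^2$. Heat kernel methods then give
\[ b(M)\le C^n\Big(\frac{\Lambda}{n^2}\Big)^{n/2}. \]
So an exponential bound calls for $\Lambda=O(n^2)$. This is already the size of $\RR$ on the unit sphere, where $\RR=p(n-p)$ on $p$-forms. Hence we cannot afford to lose any unbounded factor.

The usual estimate for $\RR$ passes through the curvature operator \cite{GM}. Its eigenvalues are $O(n)$ by \cite{BK}, and this order is attained on complex projective space. One obtains $\Lambda=O(n^3)$. Recent work of Ge \cite{Ge} and Zhang \cite{Zha} (see also \cite{LMP}) estimates $\RR$ for tensors of non-negative sectional curvature in terms of the scalar curvature. For our purpose, estimates of this type again give only $O(n^3)$; see Subsection~\ref{subsec_limit}. An inequality of Christiansen \cite{Chr} for fermionic two-body operators bounds $\RR$ in terms of the Hilbert--Schmidt norm of the curvature tensor and gives $\Lambda=O(n^{5/2})$.

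We will show that $\Lambda=\frac52n^2$ is admissible. Following Christiansen, who traces the idea to Bell \cite{Bell}, we bound the square of a quartic expression in exterior and interior multiplications by an anticommutator of cubic expressions, which is again quartic. The same cancellation is used by Hastings and O'Donnell \cite{HO}. We then observe that the coefficients of the new quartic expression obey a bound of the same kind as a sectional curvature bound. So the unknown optimal constant satisfies a quadratic inequality, which determines its order.

\subsection{Outline}
Section~\ref{sec_conv} fixes notation and collects the facts about heat kernels that we need. Each later section first states its results and then proves them.

In Section~\ref{sec_W} we show that on $p$-forms
\[ \|\RR_p\|\le 5n\min\{p,n-p\}\,\kappa, \]
where $\kappa$ is the largest absolute value of a sectional curvature at the given point.

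In Section~\ref{sec_diam} we deduce a pointwise bound on harmonic forms and prove (\ref{eq_intro_diam}).

In Section~\ref{sec_pinched} we prove (\ref{eq_intro_pinched}), together with the bound $b_p\le(en/p)^{6p/\delta}$ in each degree $1\le p\le n/2$. Both results only use a lower bound on the Ricci curvature and the bound $|{\sec}|\le 1$.

In Section~\ref{sec_vol} we prove (\ref{eq_intro_chi}) and similar volume bounds for Betti and $L^2$-Betti numbers.

In Section~\ref{sec_int} we replace the pointwise curvature bound by an integral one. For instance, if $\Ric\ge0$ and $D=\diam M$, then
\[ b(M)\le \frac{330^n}{|M|}\int_M(1+D^2\kappa)^{n/2}\,dg. \]

\subsection{Limitations and outlook}\label{subsec_limit}
We do not prove Gromov's conjecture. Our bounds have a base larger than $2$, and they all involve the curvature from above, at least in an integral sense. Since we use Hodge theory, we also obtain no information on homology with coefficients in a finite field.

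The following example indicates why a lower curvature bound alone requires a further idea. Subtract the curvature tensor of the unit sphere from the Fubini--Study tensor with $1\le\sec\le4$. The difference has non-negative sectional curvature and scalar curvature $3n$. Its Weitzenb\"ock operator has the eigenvalue $-p(n-p)$ on the power of the K\"ahler form of degree $p$. So near the middle degree, a lower bound on $\RR$ by a multiple of the scalar curvature must lose a factor of order $n$.

\section{Conventions and basic definitions}\label{sec_conv}
\subsection{Constants and notation}
All constants in the theorems below are explicit, and we have not tried to optimize them. Manifolds are connected, without boundary and of dimension $n\ge2$; they need not be orientable. We write $B(x,r)$ for the closed distance ball and $|X|$ for the volume of a set $X$. Betti numbers are taken with real coefficients.

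Our sign convention for the curvature tensor is that $R(x,y,x,y)$ is the sectional curvature of the plane spanned by orthonormal vectors $x,y$. At each point we set
\[ \kappa:=\max_{\sigma}|{\sec}(\sigma)|, \]
where $\sigma$ ranges over all tangent $2$-planes.

\subsection{Tensors and forms}
Let $V$ be a Euclidean space with orthonormal basis $e_1,\dots,e_n$, which we identify with its dual. The {\bf injective norm} of a $k$-linear form $T$ on $V$ is
\[ \|T\|:=\max\big\{|T(x_1,\dots,x_k)|\;:\;|x_1|=\dots=|x_k|=1\big\}. \]
For a linear operator, $\|\cdot\|$ is the operator norm. The Hilbert--Schmidt norm is denoted by $|\cdot|$. A bilinear form $A$ on $V$ satisfies
\begin{equation}\label{eq_HS}
 |A|^2\le n\|A\|^2.
\end{equation}

On $\Lambda^*V$ let $\eps_i$ be exterior multiplication by $e_i$ and let $\iota_i$ be its adjoint. Then
\begin{equation}\label{eq_CAR}
 \eps_i\eps_j+\eps_j\eps_i=0,\qquad \iota_i\iota_j+\iota_j\iota_i=0,\qquad \eps_i\iota_j+\iota_j\eps_i=\delta_{ij},
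\end{equation}
and $\sum_i|\iota_i\xi|^2=p|\xi|^2$ for $\xi\in\Lambda^pV$. For a symmetric bilinear form $A$ and a $4$-linear form $T$ we define
\[ D_A:=\sum_{i,j}A_{ij}\,\eps_i\iota_j,\qquad H_T:=\sum_{i,j,k,l}T_{ijkl}\,\eps_i\eps_j\iota_l\iota_k. \]
Both operators preserve the degree. By diagonalizing $A$ we see that
\begin{equation}\label{eq_DA}
 \big\|D_A|_{\Lambda^pV}\big\|\le p\|A\|.
\end{equation}
In this notation the Weitzenb\"ock formula reads
\begin{equation}\label{eq_Weitz}
 dd^*+d^*d=\nabla^*\nabla+\RR,\qquad \RR=D_{\Ric}-\tfrac12H_R.
\end{equation}
We call $\RR$ the {\bf Weitzenb\"ock operator} and write $\RR_p$ for its restriction to $p$-forms. It is symmetric, and the Hodge star of either local orientation conjugates $\RR_p$ to $\RR_{n-p}$.

\subsection{Heat kernels}
Let $(M,g)$ be complete. We denote by $P_t=e^{t\triangle}$ the heat semigroup on functions and by $K_t(x,y)$ its kernel. By the semigroup property,
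\begin{equation}\label{eq_K_L2}
 K_t(x,x)=\int_M K_{t/2}^2(x,\cdot)\,dg.
\end{equation}

We will use two known results. The first is Wang's dimension-free Harnack inequality \cite{Wang}. If $\Ric\ge-k$ for some $k\ge0$, then for bounded measurable $f\ge0$
\begin{equation}\label{eq_Wang}
 (P_sf)^2(x)\le (P_sf^2)(y)\exp\Big(\frac{k\,d^2(x,y)}{1-e^{-2ks}}\Big).
\end{equation}
For $k=0$ the exponent is to be read as $d^2(x,y)/2s$.

The second is semigroup domination \cite{HSU, Gun}. Let $E\to M$ be a Euclidean vector bundle with a metric connection. Let $W$ be a smooth, bounded field of symmetric endomorphisms of $E$ with $W\ge-\Lambda$, and put $L:=\nabla^*\nabla+W$. Then for every $L^2$-section $\psi$
\begin{equation}\label{eq_dom}
 |e^{-sL}\psi|\le e^{\Lambda s}P_s|\psi|.
\end{equation}

The next two lemmas are standard consequences. We include the proofs, because it matters to us that they contain no hidden dimensional constants.

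\begin{Lemma}\label{Lem_K}
If $\Ric\ge-k$ with $k\ge0$, then for all $x\in M$ and $r,t>0$
\[ K_t(x,x)\le\frac{\exp(r^2/t+kr^2)}{|B(x,r)|}. \]
\end{Lemma}

\begin{proof}
Apply (\ref{eq_Wang}) with $s=t/2$ and note that $k/(1-e^{-kt})\le 1/t+k$. Integrating over $y\in B(x,r)$ gives
\[ |B(x,r)|\,(P_{t/2}f)^2(x)\le \exp(r^2/t+kr^2)\int_Mf^2\,dg. \]
Now take the supremum over all bounded $f\ge0$ of unit $L^2$-norm and use (\ref{eq_K_L2}).
\end{proof}

\begin{Lemma}\label{Lem_spec}
Let $E$, $L$ and $\Lambda$ be as in (\ref{eq_dom}) and let $N$ be the rank of $E$. If $(\phi_j)$ is an $L^2$-orthonormal family of eigensections of $L$ with eigenvalues at most $\lambda$, then for all $x\in M$ and $t>0$
\[ \sum_j|\phi_j(x)|^2\le Ne^{(\lambda+\Lambda)t}K_t(x,x). \]
\end{Lemma}

\begin{proof}
We may assume that the family is finite. Any $\phi$ in its span can be written as $\phi=e^{-tL/2}\psi$ with $\|\psi\|_{L^2}\le e^{\lambda t/2}\|\phi\|_{L^2}$. By (\ref{eq_dom}), (\ref{eq_K_L2}) and the Cauchy--Schwarz inequality,
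\[ |\phi(x)|^2\le e^{\Lambda t}(P_{t/2}|\psi|)^2(x)\le e^{(\lambda+\Lambda)t}K_t(x,x)\|\phi\|_{L^2}^2. \]
This bounds the operator norm of the evaluation map $\phi\mapsto\phi(x)$. The lemma follows, since this map has rank at most $N$ and its squared Hilbert--Schmidt norm is $\sum_j|\phi_j(x)|^2$.
\end{proof}

\section{A bound on the Weitzenb\"ock operator}\label{sec_W}
\subsection{Statement of the results}
All later sections depend on the following pointwise bound.

\begin{Theorem}\label{Thm_W}
At each point of a Riemannian $n$-manifold and for $0\le p\le n$ we have
\[ \|\RR_p\|\le5n\min\{p,n-p\}\,\kappa. \]
In particular, $\|\RR\|\le\frac52n^2\kappa$.
\end{Theorem}

The right-hand side is at most $10p(n-p)\kappa$. So the round sphere shows that the theorem is optimal up to a factor of $10$, in every dimension and degree.

The theorem will follow from an estimate for arbitrary $4$-linear forms. It is essential for the proof that we do not restrict ourselves to tensors with the symmetries of a curvature tensor.

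\begin{Proposition}\label{Prop_H}
For any $4$-linear form $T$ on an $n$-dimensional Euclidean space $V$ we have
\[ \big\|H_T|_{\Lambda^pV}\big\|\le6np\,\|T\|. \]
\end{Proposition}

\subsection{Proof of Proposition~\ref{Prop_H}}
\begin{proof}
Fix $n$ and $p\ge1$; the case $p=0$ is trivial. Let $Z$ be the smallest constant such that
\begin{equation}\label{eq_Z}
 \big\|H_T|_{\Lambda^pV}\big\|\le Z\|T\|\qquad\text{for all $4$-linear forms $T$ on $V$.}
\end{equation}
It is finite, because the space of such forms is finite dimensional.

Consider a form $T$ with $\|T\|\le1$. Antisymmetrizing $T$ in its first two arguments does not change $H_T$ and does not increase $\|T\|$. So we may assume that $T_{ijkl}=-T_{jikl}$. Set
\[ B_{kl}:=\sum_{i,j}T_{ijkl}\,\eps_i\eps_j,\qquad Q_k:=\sum_lB_{kl}\,\iota_l,\qquad\text{so that}\qquad H_T=\sum_kQ_k\iota_k. \]
For unit vectors $\xi,\eta\in\Lambda^pV$ the Cauchy--Schwarz inequality gives
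\begin{multline}\label{eq_CS}
 \langle H_T\xi,\eta\rangle^2=\Big(\sum_k\langle\iota_k\xi,Q_k^*\eta\rangle\Big)^2\le p\sum_k|Q_k^*\eta|^2\\
 \le p\,\Big\langle\sum_k(Q_kQ_k^*+Q_k^*Q_k)\eta,\eta\Big\rangle.
\end{multline}
The terms of order six cancel in the last expression. The following identity is a reordered form of the one in \cite{Chr}.

\begin{Claim}\label{Cl_anti}
We have
\[ \sum_k(Q_kQ_k^*+Q_k^*Q_k)=H_{T'}+2D_G-4H_{T''}, \]
where
\begin{align*}
 T'(x,y,z,w)&:=\sum_{k,l}T(x,y,e_k,e_l)\,T(z,w,e_k,e_l),\\
 T''(x,y,z,w)&:=\sum_{i,k}T(e_i,w,e_k,x)\,T(e_i,y,e_k,z),\\
 G(x,y)&:=\sum_{i,j,k}T(e_i,e_j,e_k,x)\,T(e_i,e_j,e_k,y).
\end{align*}
\end{Claim}

\begin{proof}
We have $B_{kc}^*=\sum_{i,b}T_{ibkc}\,\iota_b\iota_i$ and $Q_k^*=\sum_c\eps_cB_{kc}^*$. By (\ref{eq_CAR}), $B_{kl}$ commutes with $\eps_c$ and $B_{kc}^*$ commutes with $\iota_l$. Hence
\begin{align*}
 Q_kQ_k^*&=\sum_{l,c}B_{kl}\,\iota_l\eps_c\,B_{kc}^*=\sum_lB_{kl}B_{kl}^*-\sum_{l,c}\eps_c\,B_{kl}B_{kc}^*\,\iota_l,\\
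 Q_k^*Q_k&=\sum_{l,c}\eps_c\,B_{kc}^*B_{kl}\,\iota_l.
\end{align*}
Since $\sum_{k,l}B_{kl}B_{kl}^*=H_{T'}$, we obtain
\begin{equation}\label{eq_anti_1}
 \sum_k(Q_kQ_k^*+Q_k^*Q_k)=H_{T'}+\sum_{k,l,c}\eps_c\,[B_{kc}^*,B_{kl}]\,\iota_l.
\end{equation}
The antisymmetry of $T$ implies $[\iota_i,B_{kl}]=2\sum_jT_{ijkl}\,\eps_j$. Therefore
\begin{align*}
 [B_{kc}^*,B_{kl}]&=\sum_{i,b}T_{ibkc}\big(\iota_b[\iota_i,B_{kl}]+[\iota_b,B_{kl}]\iota_i\big)\\
 &=2\sum_{i,b,j}T_{ibkc}T_{ijkl}\,(\iota_b\eps_j-\eps_j\iota_b)\\
 &=2\sum_{i,j}T_{ijkc}T_{ijkl}-4\sum_{i,b,j}T_{ibkc}T_{ijkl}\,\eps_j\iota_b.
\end{align*}
In the second step we have exchanged the names of $i$ and $b$ in the second summand. Inserting this into (\ref{eq_anti_1}), we find that the last sum there equals
\[ 2\sum_{c,l}G_{cl}\,\eps_c\iota_l-4\sum_{c,j,l,b}T''_{cjlb}\,\eps_c\eps_j\iota_b\iota_l=2D_G-4H_{T''}.\qedhere \]
\end{proof}

Next we bound the new tensors. Inserting unit vectors into any two arguments of $T$ leaves a bilinear form of norm at most $1$. By (\ref{eq_HS}), its Hilbert--Schmidt norm is at most $\sqrt n$. For unit vectors $x,y,z,w$, each of $T'(x,y,z,w)$ and $T''(x,y,z,w)$ is the inner product of two such bilinear forms, and $G(x,y)$ is a sum of $n$ such inner products. Thus
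\[ \|T'\|\le n,\qquad\|T''\|\le n,\qquad\|G\|\le n^2. \]
We now apply (\ref{eq_Z}) to $T'$ and $T''$, and (\ref{eq_DA}) to $G$. By (\ref{eq_CS}) and Claim~\ref{Cl_anti},
\[ \langle H_T\xi,\eta\rangle^2\le p\,(5nZ+2n^2p). \]
Taking the supremum over $\xi$, $\eta$ and $T$ yields
\[ Z^2\le5np\,Z+2(np)^2. \]
It follows that $Z\le\frac12(5+\sqrt{33})\,np\le6np$.
\end{proof}

\subsection{Proof of Theorem~\ref{Thm_W}}
\begin{proof}
We first recall the proof of Berger's inequality in the form
\begin{equation}\label{eq_Berger}
 \|R\|\le\tfrac43\kappa.
\end{equation}
The form $S(x,z;y,w):=\frac12\big(R(x,y,z,w)+R(x,w,z,y)\big)$ is symmetric in $x,z$ and in $y,w$, and $|S(x,x;y,y)|\le\kappa|x|^2|y|^2$. A symmetric bilinear form attains its norm on the diagonal. Using this once for each pair of arguments, we get $\|S\|\le\kappa$. By the first Bianchi identity,
\[ S(x,z;y,w)-S(x,w;y,z)=\tfrac32R(x,y,z,w), \]
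which proves (\ref{eq_Berger}).

Since $\|{\Ric}\|\le(n-1)\kappa$, we obtain from (\ref{eq_Weitz}), (\ref{eq_DA}), (\ref{eq_Berger}) and Proposition~\ref{Prop_H} that
\[ \|\RR_p\|\le p(n-1)\kappa+\tfrac12\cdot6np\cdot\tfrac43\kappa\le5np\,\kappa. \]
The theorem follows because $\|\RR_p\|=\|\RR_{n-p}\|$.
\end{proof}

\section{Betti number bounds for bounded curvature and diameter}\label{sec_diam}
\subsection{Statement of the results}
Our first application is the following.

\begin{Theorem}\label{Thm_diam}
Let $(M,g)$ be a closed Riemannian $n$-manifold with $|{\sec}|\le1$ and $\diam\le D$. Then
\[ b(M)\le2^ne^{5nD}\qquad\text{and}\qquad b(M)\le130^ne^{(n-1)D}. \]
\end{Theorem}

To interpret the first bound, let $\beta(n,D)$ be the largest total Betti number in this class. The class contains flat tori, so
\[ 2\le\beta(n,D)^{1/n}\le2e^{5D}. \]
In particular, $\beta(n,D)^{1/n}\to2$ as $D\to0$, \emph{uniformly in $n$}.

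The theorem will be obtained by integrating a local bound. If $(M,g)$ is complete, then we define the {\bf density of harmonic $p$-forms} by
\[ \Theta_p(x):=\sum_j|\omega_j(x)|^2, \]
where $(\omega_j)$ is an orthonormal basis of the space of $L^2$-harmonic $p$-forms. We set $\Theta:=\sum_p\Theta_p$. If $M$ is closed, then by Hodge theory
\begin{equation}\label{eq_Hodge}
 b_p(M)=\int_M\Theta_p\,dg.
\end{equation}

\begin{Proposition}\label{Prop_Theta}
Let $(M,g)$ be complete with $|{\sec}|\le1$ and $\Ric\ge-k$, where $k\ge0$. Then for all $x\in M$ and $r,t>0$
\begin{align}
 \Theta_p(x)&\le\binom np\, e^{5n\min\{p,n-p\}t}\,K_t(x,x),\label{eq_Theta_p}\\
 \Theta(x)&\le\frac{2^n\exp(\sqrt{10}\,nr+kr^2)}{|B(x,r)|},\label{eq_Theta_r}\\
 \Theta(x)&\le\frac{130^n}{|B(x,1)|}.\label{eq_Theta_1}
\end{align}
\end{Proposition}

For example, if a closed manifold with $|{\sec}|\le1$ is covered by $N$ balls of radius $\frac12$, then integrating (\ref{eq_Theta_1}) over each of them gives $b(M)\le130^nN$.

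\subsection{Proofs}
\begin{proof}[Proof of Proposition~\ref{Prop_Theta}.]
The bound (\ref{eq_Theta_p}) follows from Theorem~\ref{Thm_W} and Lemma~\ref{Lem_spec}, applied to the Hodge Laplacian on $p$-forms with $\lambda=0$. Summing over $p$ and using Lemma~\ref{Lem_K}, we get
\[ \Theta(x)\le\frac{2^n\exp\big(\frac52n^2t+r^2/t+kr^2\big)}{|B(x,r)|}. \]
The choice $t=\sqrt{2/5}\,r/n$ gives (\ref{eq_Theta_r}). Since $|{\sec}|\le1$, we may always take $k=n-1$. Setting $r=1$ then gives (\ref{eq_Theta_1}), because $2e^{\sqrt{10}+1}<130$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm_diam}.]
Suppose first that $D\le1$. We apply (\ref{eq_Theta_r}) with $r=D$ and $k=n-1$. Since $B(x,D)=M$, we obtain from (\ref{eq_Hodge}) that
\[ b(M)\le2^ne^{(\sqrt{10}+1)nD}. \]
This implies both bounds.

Suppose now that $D\ge1$ and let $v(r):=\int_0^r\sinh^{n-1}s\,ds$. By Bishop--Gromov volume comparison, $|M|/|B(x,1)|\le v(D)/v(1)$. So (\ref{eq_Theta_r}) with $r=1$ gives
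\begin{equation}\label{eq_b_v}
 b(M)\le2^ne^{(\sqrt{10}+1)n}\,\frac{v(D)}{v(1)}.
\end{equation}
The function $s\mapsto s^{-1}e^{-s}\sinh s$ is decreasing. Hence $\sinh(Ds)\le De^{D-1}\sinh s$ for $0\le s\le1$, and therefore
\[ \frac{v(D)}{v(1)}\le D^ne^{(n-1)(D-1)}\le e^{2n(D-1)}. \]
Together with (\ref{eq_b_v}), this proves the first bound. For the second bound we use $v(1)\ge1/n$ and $\sinh s\le\frac12e^s$, which give
\[ \frac{v(D)}{v(1)}\le\frac{n}{(n-1)2^{n-1}}\,e^{(n-1)D}\le e^{(n-1)D}.\qedhere \]
\end{proof}

\section{Betti number bounds for positively pinched manifolds}\label{sec_pinched}
\subsection{Statement of the result}
The assumptions of the next theorem hold in particular if $\delta\le\sec\le1$.

\begin{Theorem}\label{Thm_pinched}
Let $0<\delta\le1$ and let $(M,g)$ be a closed Riemannian $n$-manifold with $|{\sec}|\le1$ and $\Ric\ge\delta(n-1)$. Then
\begin{equation}\label{eq_pinched_total}
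 b(M)\le55^n\,\delta^{-n/2}.
\end{equation}
Moreover, for $1\le p\le n/2$,
\begin{equation}\label{eq_pinched_p}
 \max\{b_p(M),\,b_{n-p}(M)\}\le\Big(\frac{en}p\Big)^{6p/\delta}.
\end{equation}
\end{Theorem}

Recall that $(n/p)^p\le\binom np\le(en/p)^p$. So (\ref{eq_pinched_p}) bounds each Betti number of $M$ by a power of the corresponding Betti number of the torus, with an exponent that depends on $\delta$ alone.

\subsection{Proof}
\begin{proof}
By Myers' theorem, $\diam M\le\pi\delta^{-1/2}$. Let $r:=1/\sqrt{10}$. Volume comparison gives $|M|/|B(x,r)|\le(\pi\delta^{-1/2}/r)^n$. So by (\ref{eq_Hodge}) and (\ref{eq_Theta_r}) with $k=0$,
\[ b(M)\le(2e\pi\sqrt{10})^n\,\delta^{-n/2}. \]
This proves (\ref{eq_pinched_total}), since $2e\pi\sqrt{10}<55$.

For (\ref{eq_pinched_p}) we use the comparison theorem of B\'erard and Gallot \cite{BG}. It states that the heat trace of a closed $n$-manifold with $\Ric\ge n-1$ is, at each time, at most that of the unit sphere $S^n$. The eigenvalues of $S^n$ are $j(j+n-1)\ge jn$ for $j=0,1,\dots$, with multiplicities at most $\binom{n+j}j$. Applying the comparison to the metric $\delta g$ and writing $z:=e^{-n\delta t}$, we obtain
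\[ \int_MK_t(x,x)\,dg(x)\le\sum_{j=0}^\infty\binom{n+j}jz^j=(1-z)^{-(n+1)}. \]
So by (\ref{eq_Hodge}) and (\ref{eq_Theta_p}), for every $z\in(0,1)$,
\[ \max\{b_p(M),\,b_{n-p}(M)\}\le\binom np\,z^{-5p/\delta}\,(1-z)^{-(n+1)}. \]
Choose $z=p/n\le\frac12$. Since $(1-z)^{-1}\le4^z$ on $[0,\frac12]$, the last factor is at most $8^p\le e^{5p/\delta}$. Hence the right-hand side is at most $(en/p)^{p+5p/\delta}$, which implies (\ref{eq_pinched_p}).
\end{proof}

\section{Bounds in terms of the volume}\label{sec_vol}
\subsection{Statement of the results}
If $M$ is closed and $n=2m$, then the Chern--Gauss--Bonnet theorem states that $\chi(M)=\int_M\Eu\,dg$, where
\[ \Eu:=\frac1{(8\pi)^mm!}\sum_{\sigma,\tau}\sgn(\sigma)\sgn(\tau)\prod_{a=1}^mR_{\sigma(2a-1)\sigma(2a)\tau(2a-1)\tau(2a)} \]
and $\sigma,\tau$ range over the permutations of $\{1,\dots,n\}$. On the unit sphere, $\Eu=2/|S^n|$. No curvature tensor with $\kappa\le1$ exceeds this value by more than an exponential factor:

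\begin{Theorem}\label{Thm_Euler}
At each point of a Riemannian manifold of even dimension $n$ we have
\[ |{\Eu}|\le9^n\cdot\frac2{|S^n|}\,\kappa^{n/2}. \]
\end{Theorem}

Recall from \cite{Gro82} that the minimal volume $\MinVol(M)$ of a closed manifold is the infimum of the volumes of all metrics with $|{\sec}|\le1$. Integrating the bound above gives:

\begin{Corollary}\label{Cor_MinVol}
If $M$ is closed and of even dimension $n$, then
\[ \MinVol(M)\ge9^{-n}\cdot\tfrac12|S^n|\,|\chi(M)|. \]
In particular, $9^{-n}|S^n|\le\MinVol(S^n)\le|S^n|$.
\end{Corollary}

So the best constant $c_n$ in the inequality $\MinVol\ge c_n|\chi|$ lies between $\frac129^{-n}|S^n|$ and $\frac12|S^n|$. Equivalently, $\log c_n=-\frac n2\log n+O(n)$.

For the Betti numbers we have the following analog. We denote by $b_p^{(2)}(M)$ the $L^2$-Betti numbers of the universal cover $\widetilde M$.

\begin{Theorem}\label{Thm_vol}
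Let $(M,g)$ be a closed Riemannian $n$-manifold with $|{\sec}|\le1$.
\begin{itemize}
\item[(a)] If the injectivity radius of $M$ is at least $1$, then $b(M)\le410^n\,|M|/|S^n|$.
\item[(b)] If the injectivity radius of $\widetilde M$ is at least $1$, for example if $-1\le\sec\le0$, then $\sum_pb_p^{(2)}(M)\le410^n\,|M|/|S^n|$.
\end{itemize}
\end{Theorem}

In even dimensions both bounds are optimal up to the value of the constant $410$. Indeed, both left-hand sides are at least $|\chi(M)|$, and this equals $2|M|/|S^n|$ if $\sec\equiv\pm1$.

\subsection{Proofs}
\begin{proof}[Proof of Theorem~\ref{Thm_Euler}.]
We use Patodi's algebraic identity \cite{Pat}, which in our notation reads
\[ \Eu=\frac{(-1)^m}{(4\pi)^mm!}\sum_{p=0}^n(-1)^p\tr\big(\RR_p^m\big). \]
By Theorem~\ref{Thm_W}, the absolute value of the sum is at most $2^n(\frac52n^2\kappa)^m=10^mn^n\kappa^m$. Since $\frac12|S^n|=(4\pi)^mm!/n!$, it follows that
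\[ \tfrac12|S^n|\,|{\Eu}|\le10^{n/2}\,\frac{n^n}{n!}\,\kappa^{n/2}\le(\sqrt{10}\,e)^n\kappa^{n/2}\le9^n\kappa^{n/2}.\qedhere \]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm_vol}.]
Let $X:=M$ in case (a) and $X:=\widetilde M$ in case (b). By G\"unther's volume comparison theorem, a ball of radius $1$ in $X$ has at least the volume of a ball of radius $1$ in $S^n$. By Bishop--Gromov comparison on $S^n$, the latter is at least $\pi^{-n}|S^n|$. So (\ref{eq_Theta_1}) implies that on $X$
\[ \Theta\le\frac{(130\pi)^n}{|S^n|}\le\frac{410^n}{|S^n|}. \]
Assertion (a) follows from (\ref{eq_Hodge}). Assertion (b) follows because $b_p^{(2)}(M)$ is the integral of the function $\Theta_p$ of $\widetilde M$ over a fundamental domain.
\end{proof}

\section{Betti number bounds under an integral curvature bound}\label{sec_int}
\subsection{Statement of the results}
In this last section the sectional curvature is allowed to be large on a small set.

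\begin{Theorem}\label{Thm_int}
Let $(M,g)$ be a closed Riemannian manifold of dimension $n\ge3$ with $\Ric\ge-(n-1)r^{-2}$ for some $r>0$. Then
\[ b(M)\le330^n\int_M\frac{(1+r^2\kappa(x))^{n/2}}{|B(x,r)|}\,dg(x). \]
\end{Theorem}

Bounds for Betti numbers by $L^{n/2}$-norms of the curvature were obtained in \cite{BB}. What is new here is that the constant is only exponential in $n$, although $\kappa$ only measures sectional curvatures. Taking $r$ to be the diameter gives:

\begin{Corollary}\label{Cor_int}
If $(M,g)$ is closed, $n\ge3$, $D=\diam M$ and $\Ric\ge-(n-1)D^{-2}$, then
\[ b(M)\le\frac{330^n}{|M|}\int_M(1+D^2\kappa)^{n/2}\,dg. \]
\end{Corollary}

So if the total Betti numbers of a sequence of non-negatively curved manifolds grow faster than exponentially in the dimension, then the normalized $L^{n/2}$-norms of $D^2\kappa$ must tend to infinity.

\subsection{Proof}
\begin{proof}[Proof of Theorem~\ref{Thm_int}.]
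We combine Theorem~\ref{Thm_W} with the proof of the Cwikel--Lieb--Rozenblum inequality due to Rumin \cite{Rum} and Frank \cite{Fra}.

After rescaling we may assume that $r=1$. Consider the operator $L:=\nabla^*\nabla+n^2$ on forms of all degrees. Let $(\phi_j)$ be an orthonormal basis of eigenforms, with eigenvalues $\lambda_j\ge n^2$, and set
\[ A(x):=\frac{50^n}{n^n\,|B(x,1)|}. \]

\begin{Claim}\label{Cl_low}
For all $x\in M$ and $\lambda>0$ we have
\[ \sum_{\lambda_j\le\lambda}\lambda_j^{-1}|\phi_j(x)|^2\le3A(x)\,\lambda^{n/2-1}. \]
\end{Claim}

\begin{proof}
Fix $x$ and let $F(\lambda):=\sum_{\lambda_j\le\lambda}|\phi_j(x)|^2$. Then $F(\lambda)=0$ for $\lambda<n^2$. For $\lambda\ge n^2$ put $t:=n/\lambda$ and $\rho:=n/\sqrt\lambda\le1$. Lemmas~\ref{Lem_spec} and \ref{Lem_K} give
\[ F(\lambda)\le2^ne^{\lambda t}K_t(x,x)\le\frac{2^n\exp(\lambda t+\rho^2/t+(n-1)\rho^2)}{|B(x,\rho)|}\le\frac{2^ne^{3n}}{|B(x,\rho)|}. \]
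Since $s\le\sinh s\le\frac65s$ on $[0,1]$, volume comparison implies that $|B(x,1)|\le(\frac6{5\rho})^n|B(x,\rho)|$. As $\frac{12}5e^3<50$, we conclude that $F(\lambda)\le A(x)\lambda^{n/2}$ for all $\lambda>0$. So the sum in the claim equals
\[ \frac{F(\lambda)}\lambda+\int_0^\lambda\frac{F(s)}{s^2}\,ds\le\frac n{n-2}A(x)\,\lambda^{n/2-1}\le3A(x)\,\lambda^{n/2-1}.\qedhere \]
\end{proof}

Let $b:=b(M)$. Choose a basis $\omega_1,\dots,\omega_b$ of the space of harmonic forms such that the forms $L^{1/2}\omega_i$ are $L^2$-orthonormal, and set
\[ u:=\sum_{i=1}^b|\omega_i|^2,\qquad U:=\tfrac52n^2(1+\kappa). \]
By (\ref{eq_Weitz}) we have $L\omega_i=(n^2-\RR)\omega_i$. So Theorem~\ref{Thm_W} implies
\begin{equation}\label{eq_b_upper}
 b=\sum_i\int_M\langle L\omega_i,\omega_i\rangle\,dg\le\int_MUu\,dg.
\end{equation}

Next we bound $b$ from below. Let $\Pi_\lambda$ be the orthogonal projection onto the span of the $\phi_j$ with $\lambda_j\le\lambda$. For $\xi\in\Lambda^*T_x^*M$ we have
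\[ \langle(\Pi_\lambda\omega_i)(x),\xi\rangle=\Big\langle L^{1/2}\omega_i,\;\sum_{\lambda_j\le\lambda}\lambda_j^{-1/2}\langle\phi_j(x),\xi\rangle\,\phi_j\Big\rangle_{L^2}. \]
We apply Bessel's inequality and sum over an orthonormal basis of vectors $\xi$. By Claim~\ref{Cl_low} this gives
\[ \sum_i|\Pi_\lambda\omega_i|^2\le3A\,\lambda^{n/2-1}. \]
Define the function $\mu:M\to[0,\infty)$ by
\begin{equation}\label{eq_mu}
 u=12A\,\mu^{n/2-1}.
\end{equation}
At any point where $\lambda\le\mu$ we have $\sum_i|\Pi_\lambda\omega_i|^2\le\frac14u$, and hence $\sum_i|\omega_i-\Pi_\lambda\omega_i|^2\ge\frac14u$ by the triangle inequality. Expanding in eigenforms and using Fubini's theorem, we therefore find
\begin{equation}\label{eq_b_lower}
 b=\sum_i\|L^{1/2}\omega_i\|_{L^2}^2=\int_M\int_0^\infty\sum_i|\omega_i-\Pi_\lambda\omega_i|^2\,d\lambda\,dg\ge\frac14\int_M\mu u\,dg.
\end{equation}

Where $\mu\ge8U$ we have $Uu\le\frac18\mu u$. Where $\mu<8U$, (\ref{eq_mu}) gives $Uu\le\frac32A(8U)^{n/2}$. So (\ref{eq_b_upper}) and (\ref{eq_b_lower}) yield
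\[ b\le\frac b2+\frac32\int_MA\,(8U)^{n/2}\,dg. \]
It follows that
\[ b\le3\,(50\sqrt{20})^n\int_M\frac{(1+\kappa(x))^{n/2}}{|B(x,1)|}\,dg(x). \]
Since $n\ge3$ and $3^{1/3}\cdot50\sqrt{20}<330$, this proves the theorem.
\end{proof}

\end{document}
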